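# Global smoothness and stability of the two-phase Stefan problem near Reifenberg-flat interfaces

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the two-phase Stefan problem without surface tension in a bounded domain of $\mathbb R^d$, $d\ge2$. The initial interface is Reifenberg flat (for example, $C^1$). The initial temperature has the physical sign and is small in a scale-invariant Morrey norm (for example, small in $L^\infty$). We prove that the solution is $C^\infty$ for all $t>0$ and that the interface converges in every $C^k$ to a smooth steady state. In each phase the temperature is asymptotic to the first eigenfunction of the limiting domain. The smallness threshold depends only on the dimension. This removes the $H^6$ smallness and the non-degeneracy, compatibility and frequency conditions from the stability theorem of Hadžić, Navarro and Shkoller. We also show that smallness in $L^p$, $p<\infty$, is not sufficient.

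## 1. Introduction to the problem

### 1.1. Problem formulation

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded connected open set with $C^\infty$ boundary. An *interface* is the boundary $\Gamma$ of a connected open set $\Omega^-\Subset\Omega$, the solid, such that the liquid $\Omega^+=\Omega\setminus\overline{\Omega^-}$ is also connected. The two-phase Stefan problem for a temperature $u$ and a moving interface $\Gamma(t)$ is

$$
\begin{aligned}
u_t&=\Delta u&&\text{in }\Omega^\pm(t),\\
u=0,\quad V&=|\nabla u^-|-|\nabla u^+|&&\text{on }\Gamma(t),\\
\partial_nu&=0&&\text{on }\partial\Omega,
\end{aligned}\tag{1.1}
$$

with $u(0)=u_0$ and $\Gamma(0)=\Gamma_0$. Here $u^\pm=\max(\pm u,0)$, and $V$ is the normal velocity towards the liquid. We always assume that

$$\pm u_0\ge0\quad\text{in }\Omega_0^\pm.\tag{1.2}$$

The weak form of (1.1) is

$$\partial_t(u+\chi)=\Delta u,\qquad 1_{\{u>0\}}\le\chi\le1_{\{u\ge0\}},\qquad \chi(0)=\chi_0:=1_{\Omega_0^+},\tag{1.3}$$

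with the Neumann condition on $\partial\Omega$. For bounded data it has a unique solution, and any two solutions satisfy

$$\|(u+\chi)(t)-(\tilde u+\tilde\chi)(t)\|_{L^1}\le\|(u_0+\chi_0)-(\tilde u_0+\tilde\chi_0)\|_{L^1};\tag{1.4}$$

see [Fr, Me2]. By (1.4) the solution map extends to $u_0\in L^1(\Omega)$, with $u+\chi\in C([0,\infty);L^1)$. "The solution" always means this one.

We call the solution *smooth on $(0,T)$* if $\chi(t)=1_{\Omega^+(t)}$ for a $C^\infty$ family of $C^\infty$ interfaces, $u$ is $C^\infty$ on the closure of each phase for $0<t<T$, and (1.1) holds pointwise.

### 1.2. Flat interfaces

Let $x\in\Gamma$ and $B_r(x)\subset\Omega$. We write $\beta(x,r)$ for the least $b\ge0$ such that, for some unit vector $\nu=\nu(x,r)$,

$$B_r(x)\cap\{y:\pm(y-x)\cdot\nu>br\}\subset\Omega^\pm.\tag{1.5}$$

For $\Gamma(t)$ we write $\beta(x,r,t)$.

**Definition 1.1.** $\Gamma$ is *$(\delta,r_0)$-flat* if $\operatorname{dist}(\Gamma,\partial\Omega)\ge r_0$ and $\beta(x,r)\le\delta$ for all $x\in\Gamma$ and $0<r\le r_0$.

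This is Reifenberg's condition. For each $\delta>0$, a $C^1$ interface is $(\delta,r_0)$-flat for some $r_0$. So is an interface that is locally a $\delta$-Lipschitz graph. A flat interface need not be a graph at any scale, and it may have infinite area.

### 1.3. Notation

We write $Q_r(x,t)=B_r(x)\times(t-r^2,t]$, $y=(y',y_d)$, $\langle y\rangle=(1+|y|^2)^{1/2}$ and $|D|=(-\Delta_{y'})^{1/2}$. Balls in $\mathbb R^{d-1}$ are denoted by $B'_r$, and $d_H$ is the Hausdorff distance.

We fix a smooth $\zeta:[0,\infty)\to[0,1]$ equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. We also fix a radial mollifier $\Theta$ that is positive exactly on $B_1$, and set $\Theta_\kappa=\kappa^{-d}\Theta(\cdot/\kappa)$. Constants $c,C$ depend only on $d$ unless stated otherwise.

### 1.4. Steady states and the size of the data

The pair $(0,\Gamma)$ is a steady state for every interface $\Gamma$. For $T\in(0,\infty]$ we measure the distance of $(u_0,\Gamma_0)$ from $(0,\Gamma_0)$ by

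$$\varepsilon=\sup_{x\in\Gamma_0,\ 0<r\le r_0}\frac1{r^d}\int_{B_r(x)}|u_0|\,dy+\min\Big\{1,\frac T{r_0^2}\Big\}\frac{\|u_0\|_{L^1(\Omega)}}{r_0^d}.\tag{1.6}$$

This quantity is invariant under the scaling $u\mapsto u(rx,r^2t)$ of (1.1). It is at most $C\|u_0\|_{L^\infty}+r_0^{-d}\|u_0\|_{L^1}$.

## 2. Main results

**Theorem 2.1 (Well-posedness and smoothing).** *There are constants $\omega_0,c,C>0$, depending only on $d$, with the following property. Let $T\in(0,\infty]$, let $\Gamma_0$ be $(\delta,r_0)$-flat, and let $u_0\in L^1(\Omega)$, $u_0\not\equiv0$, satisfy (1.2). Suppose that*

$$\omega:=\delta+\varepsilon\le\omega_0 .$$

*Then the solution is smooth on $(0,T)$. For $0<t<T$ the interface $\Gamma(t)$ is $(C\omega,cr_0)$-flat, and*

$$d_H(\Gamma(t),\Gamma_0)\le C\varepsilon^{1/d}\omega^{1-1/d}\min\{\sqrt t,r_0\}.\tag{2.1}$$

*For each sign, $|\nabla u^\pm|>0$ on $\Gamma(t)$ if $u_0^\pm\not\equiv0$, and $u^\pm\equiv0$ otherwise.*

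This contains a local theory for large data. If $\Gamma_0$ is $C^1$ and $u_0$ is continuous near $\Gamma_0$, the hypothesis holds once $r_0$, and then $T$, are chosen small. The case $T=\infty$ gives the stability theorem.

**Theorem 2.2 (Global smoothness, stability and asymptotics).** *Let the hypotheses of Theorem 2.1 hold with $T=\infty$. Then the solution is smooth on $(0,\infty)$, and $\Gamma(t)$ converges in every $C^k$ to a $C^\infty$ interface $\Gamma_\infty$ that satisfies (2.1).*

*Let $(\lambda_\pm,\varphi_\pm)$, with $\varphi_\pm>0$, be the first eigenpair of $-\Delta$ on $\Omega_\infty^\pm$, with the Dirichlet condition on $\Gamma_\infty$ and the Neumann condition on $\partial\Omega$. For large $t$, let $h(t)$ be the height of $\Gamma(t)$ over $\Gamma_\infty$ along the normal pointing into $\Omega_\infty^+$.*

*Then there are $\gamma>0$, constants $c_\pm\ge0$, and diffeomorphisms $\Psi_t:\overline{\Omega^\pm_\infty}\to\overline{\Omega^\pm(t)}$ converging exponentially to the identity, such that in every $C^k$*

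$$u^\pm(t)\circ\Psi_t=c_\pm e^{-\lambda_\pm t}\big(\varphi_\pm+O(e^{-\gamma t})\big),\tag{2.2}$$

$$h(t)=\sum_\pm\pm\frac{c_\pm}{\lambda_\pm}e^{-\lambda_\pm t}\big(|\nabla\varphi_\pm|+O(e^{-\gamma t})\big).\tag{2.3}$$

*Moreover, $c_\pm>0$ if and only if $u_0^\pm\not\equiv0$.*

One might hope that a small amount of heat suffices, without the first term of (1.6). This is false, even under a uniform bound in $L^\infty$.

**Proposition 2.3.** *For every $\delta>0$ there are a $(\delta,r_0)$-flat interface $\Gamma_0$ and a family of data $u_0$ satisfying (1.2), bounded in $L^\infty$ and with supports shrinking to a point, none of whose solutions is smooth on $(0,\infty)$. In particular, $\varepsilon$ cannot be replaced by $\|u_0\|_{L^p}$ for any $p<\infty$.*

Some bound on $\delta$ is also necessary, because sharp corners can persist [CK1], [ACS1, §10].

**Remark 2.4.** The stability theorem of Hadžić, Navarro and Shkoller [HNS, Theorem 2.2] is written for $d=2$. It assumes $H^6$ data satisfying compatibility conditions, strict signs, and a quantitative lower bound on $|\nabla u_0^\pm|$ along $\Gamma_0$. Its $H^6$ smallness threshold depends on the frequency ratios $\|u_0^\pm\|_{H^4}/\|u_0^\pm\|_{L^2}$. It yields an upper bound on the temperature with a small loss in the exponent.

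Theorem 2.2 needs none of these assumptions. It gives the exact rates and profiles and a $C^\infty$ limit, and it includes the one-phase problem. We do not claim the Sobolev energy bound of [HNS] up to $t=0$, which is meaningless for our data. The constant $\omega_0$ comes from compactness and is not explicit.

### 2.1. A brief history of prior results

Weak solutions go back to [Ka, Fr], and their temperature is continuous [CE, Di]. For regular, compatible and non-degenerate data, classical solutions exist for a short time [Me1, Me2, Bi, BS, PSS]. Koch [Ko] proved that non-degenerate classical solutions are $C^\infty$.

Athanasopoulos, Caffarelli and Salsa [ACS1, ACS2] proved the regularity of Lipschitz and of flat free boundaries. De Silva, Forcillo and Savin [DFS] gave a perturbative approach in one phase. Ferrari, Giovagnoli and Jesus [FGJ] recently treated the linearized two-phase problem with comparable fluxes. These works assume a lower bound on the heat flux. In our setting such a bound is lost as $t\to\infty$, and it may fail at $t=0$.

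The result closest to Theorem 2.1 is that of Choi and Kim [CK3], which builds on [CJK, CK2]. They prove short-time regularization from a Lipschitz interface with small constant. They assume that $\Delta u_0$ is bounded in each phase and that $|\nabla u_0|$ has a power lower bound near $\Gamma_0$.

Global classical solutions were obtained by Daskalopoulos and Lee [DL] for log-concave one-phase data. Near steady states they were obtained by Hadžić and Shkoller [HS1, HS2] in one phase and in [HNS] in two. Paiano and Velichkov [PV] bound the displacement of the phases of weak solutions in terms of $\|u_0\|_{L^1}$, without obtaining smoothness of the interface.

### 2.2. Methodology and outline of the paper

At any one scale, the height of a flat interface approximately solves $h_t=-a(t)|D|h$, where $a$ is the sum of the two heat fluxes. We have no lower bound on $a$, so we use $\int a\,dt$ as a clock. If the clock has run for long, the flatness has improved. If it has not, the interface inherits the flatness of $\Gamma_0$.

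We derive the linearized equation by duality, testing against harmonic functions in a frame that follows the interface. This requires no backward Harnack inequality and no comparison between the two fluxes.

Several ideas are borrowed:

- The principle that the interface regularizes on the scale of the distance it has travelled is from [CJK, CK2, CK3].
- Improvement of flatness by linearization is as in [DFS].
- Bounds on distance are deduced from bounds on volume in [PV], by a different argument.
- The weighted supremum argument of Lemma 3.7 follows Simon [Si].
- The hodograph variables of §3.6 are those of [KN, Me2].

Section 3 proves Theorem 2.1, and its main step is Proposition 3.4. Section 4 proves Theorem 2.2 and Proposition 2.3. The appendix collects elementary facts on flat interfaces and caloric functions.

## 3. Local well-posedness: proof of Theorem 2.1

### 3.1. The approximate $\kappa$-problems

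Call a solution *regular* on $[0,T')$ if it is smooth on $(0,T')$, if the interface and the temperature in each phase are $C^{2,1}$ up to $t=0$, and if $\pm u>0$ in $\Omega^\pm(t)$. We quote the classical local theory: see [Me1, Me2, Bi, BS] for existence and [Ko] for smoothness.

**Theorem 3.1.** *Let $\Gamma_0$ be $C^\infty$, and let $u_0$ be $C^\infty$ on each $\overline{\Omega_0^\pm}$. Suppose that $\pm u_0>0$ on $\overline{\Omega^\pm_0}\setminus\Gamma_0$, that $u_0=0$ and $|\nabla u_0^\pm|>0$ on $\Gamma_0$, and that the compatibility conditions of all orders hold. Then the solution is regular on some interval $[0,T')$.*

The type of condition on $\partial\Omega$ is immaterial here. The weak solution is continuous [Di], so for a short time it is nonzero, caloric and smooth outside a thin neighbourhood of $\Gamma_0$. Its own values can therefore serve as Dirichlet data on the boundary of a tubular neighbourhood.

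**Lemma 3.2.** *Let $(u_0,\Gamma_0)$ be as in Theorem 2.1. For small $\kappa>0$ there are data $(u_0^\kappa,\Gamma_0^\kappa)$ as in Theorem 3.1 such that $\Gamma_0^\kappa$ is $(C\delta,r_0/4)$-flat, and their quantity (1.6), with radius $r_0/4$, is at most $C\varepsilon$. As $\kappa\to0$, we have $\Gamma_0^\kappa\to\Gamma_0$ in $d_H$ and $u_0^\kappa+\chi_0^\kappa\to u_0+\chi_0$ in $L^1$.*

*Proof.* Let $\Gamma_0^\kappa=\{\Theta_\kappa*\chi_0=\frac12\}$. By Lemma A.1(iv), it is smooth, lies within $C\delta\kappa$ of $\Gamma_0$, and is a $C\delta$-Lipschitz graph in balls of radius $\kappa$. Hence it is $(C\delta,r_0/4)$-flat.

Its phases are connected by Lemma A.1(iii). Indeed, each point is joined within its phase to a point at distance at least $cr_0$ from $\Gamma_0$. Any two such points of one phase are joined by a path at distance at least $cr_0/4$ from $\Gamma_0$.

By Borel's lemma there is $g_\kappa\in C^\infty(\overline\Omega)$ with the following properties. It has the strict signs of the phases of $\Gamma_0^\kappa$ and is constant near $\partial\Omega$. On $\Gamma_0^\kappa$ it has $|\nabla g_\kappa|=1$, and $\Delta g_\kappa$ vanishes there to infinite order. Set

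$$u_0^\kappa=\Theta_\kappa*\big(u_0\,1_{\{\operatorname{dist}(\cdot,\Gamma_0\cup\partial\Omega)>5\kappa\}}\big)+\kappa\varepsilon\,g_\kappa/\|g_\kappa\|_{L^\infty}.$$

These data are stationary to infinite order on $\Gamma_0^\kappa\cup\partial\Omega$, so all compatibility conditions hold.

For $x\in\Gamma_0^\kappa$, the first term vanishes on $B_\kappa(x)$. For $r\ge\kappa$, the integral of its modulus over $B_r(x)$ is at most $\int_{B_{3r}(x_0)}|u_0|$, where $x_0\in\Gamma_0$ is nearest to $x$. This bounds (1.6). The convergence holds because $|\Gamma_0|=0$. ∎

### 3.2. Flux identities and the bootstrap assumption

Until §3.7, $u$ is a regular solution on $[0,T')$, with $T'\le T$. Except in Proposition 3.4, its data satisfy the hypotheses of Theorem 2.1 with $r_0=1$.

Let $\mu_t^\pm=|\nabla u^\pm|\,\mathcal H^{d-1}|_{\Gamma(t)}$ and $\mu=\mu^++\mu^-$. For test functions $\phi$,

$$\frac d{dt}\int u^\pm\phi\,dx+\int\phi\,d\mu^\pm_t=\int u^\pm(\phi_t+\Delta\phi)\,dx,\tag{3.1}$$

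$$\partial_t\chi=\mu^+-\mu^-.\tag{3.2}$$

In particular $\|u(t)\|_{L^1}+\int_0^t\mu(\Omega)=\|u_0\|_{L^1}$, and

$$\int_s^t\mu(B_r(x))\le\int_{B_{2r}(x)}|u(s)|+\frac C{r^2}\int_s^t\!\!\int_{B_{2r}(x)}|u|,\tag{3.3}$$

$$|(\Omega^+(t)\triangle\Omega^+(s))\cap B_r(x)|\le\int_s^t\mu(B_r(x)).\tag{3.4}$$

We say that the solution is *parabolically flat up to scale $\bar r$* on an interval $I$ if the following holds. For all $t\in I$, $x\in\Gamma(t)$ and $r\le\bar r$, there is a single $\nu$ for which (1.5) holds with $b=b_1$ at all times $s\in I$ with $|s-t|\le r^2$. Here $b_1=b_1(d)\le10^{-3}$ is the constant of Lemma A.2.

Fix $r_1=10^{-2}$ and $r_2=10^{-4}$.

**Lemma 3.3.** *Let $\omega\le b\le c$ and $T''<T'$. Assume that $\Gamma(t)$ is $(b,r_1)$-flat for $0\le t\le T''$. Then, for $t,s\in[0,T'']$ and $x\in\Gamma(t)$:*

*(a) $d_H(\Gamma(t),\Gamma_0)\le C\varepsilon^{1/d}b^{1-1/d}\min\{\sqrt t,1\}$;*

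*(b) $\int_{B_r(x)}|u(s)|\le C\varepsilon r^d$ if $r\le r_1$ and $|s-t|\le r^2$;*

*(c) the solution is parabolically flat up to scale $r_2$ on $[0,T'']$;*

*(d) $\int_0^{T''}\!\int_{B_{r_2/4}(x)}|u|\le C\varepsilon$.*

*Proof.* Let $x_0\in\Gamma_0$. Use in (3.1) the backward heat kernel, multiplied by a cutoff supported in $B_1(x_0)$. On $B_{1/2}(x_0)$ this gives

$$|u(t)|\le e^{t\Delta}(1_{B_1(x_0)}|u_0|)+Ct\|u_0\|_{L^1}\qquad(t\le1).$$

Starting instead from time $t-1$ gives $|u(t)|\le C\|u_0\|_{L^1}\le C\varepsilon$ there for $t>1$.

The function $e^{t\Delta}1_{B_r(x_0)}$ is radially decreasing about $x_0$. So (1.6) yields

$$\int_{B_r(x_0)}|u(t)|\le C\varepsilon r^d\quad(r\le\tfrac12),\qquad |u(t)|\le C\varepsilon\ \text{ in }B_{\min\{\sqrt t,1/2\}}(x_0).\tag{3.5}$$

Put $\rho(t)=r_1\min\{\sqrt t,1\}$. Using (3.3) for $t\le1$, and the bound on the total flux for $t>1$, we get

$$\int_0^t\mu(B_r(x_0))\le C\varepsilon r^d\qquad(\rho(t)\le r\le\tfrac14).\tag{3.6}$$

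(a) Apply (3.4), (3.6) and Lemma A.1(ii) at scale $\rho(t)$. They give the asserted bound for the distance to $\Gamma(t)$ from any point of $\Gamma_0$. They also give it for the distance to $\Gamma_0$ from any point of $\Gamma(t)$ that is within $\rho(t)$ of $\Gamma_0$.

The function $\sup_{\Gamma(t)}\operatorname{dist}(\cdot,\Gamma_0)/\rho(t)$ is continuous and tends to $0$ as $t\to0$. It is at most $Cb<1$ whenever it is at most $1$. Hence the restriction on points of $\Gamma(t)$ is always met.

(b) Let $x_0\in\Gamma_0$ be nearest to $x$. If $r\ge\sqrt t/4$, then $B_r(x)\subset B_{2r}(x_0)$. Otherwise $B_r(x)\subset B_{\min\{\sqrt s,1/2\}}(x_0)$. In both cases (3.5) applies.

(c) Let $r\le r_2$ and $|s-t|\le r^2$. By (b), (3.3) and (3.4), the phases at times $s$ and $t$ differ in $B_{2r}(x)$ by a set of measure at most $C\varepsilon r^d$. By Lemma A.1(ii), $\Gamma(s)\cap B_r(x)$ lies within $Cbr$ of $\Gamma(t)$. So points farther than $Cbr$ from the plane of $\Gamma(t)$ keep their phase.

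(d) By (a), every $\Gamma(s)$ passes within $Cb$ of $x$. For $s\le T''-r_2^2$, Lemma A.2(iv) gives

$$\int_{B_{r_2/4}(x)}|u(s)|\le C\int_s^{s+r_2^2}\mu(B_{2r_2}(x)).$$

Integrate in $s$ and use (3.6). The remaining times are covered by (3.5). ∎

### 3.3. Improvement of flatness

The next statement is normalized to scale $1$. Its constant does not depend on $\Omega$.

**Proposition 3.4.** *There is $b_*=b_*(d)\in(0,1)$ with the following property. Let $b>0$ and $b_*^{-1}\le R\le b^{-1/(d+4)}$, and put $\varepsilon_*=b_*b$. Let a regular solution be parabolically flat up to scale $R^2$ on $I=[t^0,t^1]$. Assume:*

*(H1) $\beta(x,r,t)\le b\max\{1,r^{1/2}\}$ for $t\in I$, $x\in\Gamma(t)$ and $r\le R^2$.*

*(H2) $\int_{B_r(x)}|u(t)|\le\varepsilon_*r^{d+1}$ for $t\in I$, $x\in\Gamma(t)$ and $1\le r\le R^2$.*

*(H3) Either $R=b^{-1/(d+4)}$, or $\int_I\int_{B_{R^2}(x)}|u|\le\varepsilon_*R^{2d+4}$ for all $x\in\Gamma(t^1)$.*

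*(H4) Either $\beta(x,r,t^0)\le\varepsilon_*$ for all $x\in\Gamma(t^0)$ and $r\le b_*^{-1}$, or*
$$\int_I\inf_{x\in\Gamma(t)}\|u(t)\|_{L^1(B_1(x))}\,dt\ge b_*^{-1}.$$

*Then $\beta(x,1,t^1)\le b/8$ for all $x\in\Gamma(t^1)$.*

*Proof.* Suppose that there is a sequence of counterexamples with $b_*\to0$, failing at points $x^1\in\Gamma(t^1)$. We omit the index, and $o(\cdot)$ refers to this sequence. Thus $b\to0$, $R\to\infty$ and $\varepsilon_*=o(b)$. We shall prove that $\beta(x^1,1,t^1)=o(b)$ along a subsequence.

**Step 1: The moving frame.** Let $G=\Theta*\chi(t)-\frac12$. By (3.2), $|G_t|+|\nabla G_t|\le C\mu_t(B_1(z))$ at any point $z$.

Using Lemma A.1(iv), choose a zero $z(t^1)$ of $G(\cdot,t^1)$ within $Cb$ of $x^1$, and solve

$$\dot z=-G_t\nabla G/|\nabla G|^2$$

backwards in time. Then $G(z(t),t)=0$, so $z(t)$ stays within $Cb$ of $\Gamma(t)$.

Let $n=\nabla G/|\nabla G|$ at $(z(t),t)$. Let $O(t)$ be orthogonal matrices with $Oe_d=n$ and $\dot O=(\dot n\otimes n-n\otimes\dot n)O$. We use coordinates $y$ given by $x=z(t)+O(t)y$, and $B_S$ now denotes the ball $\{|y|<S\}$.

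Summing the changes of normal over dyadic scales (Lemma A.1(i)), we get

$$\Gamma(t)\cap B_{10R}\subset\{|y_d|\le Cb\langle y'\rangle^{3/2}\}\subset\{|y_d|<\tfrac12\},\tag{3.7}$$

with the liquid above this set and the solid below.

Put $\xi(y)=\zeta(|y'|/R)\zeta(|y_d|/R)$. Fix $0\le\vartheta\in C_c^\infty(B_2')$, positive on $\overline{B_1'}$ and with integral $1$. Define

$$a(t)=\int\vartheta(y')\,\xi\,d\mu_t .$$

Then

$$|\dot z|+|\dot O|\le C\mu_t(B_1)\le Ca(t)\le C\mu_t(B_3).\tag{3.8}$$

By (3.3) and (H2), $z$ moves by at most $C\varepsilon_*$ in a time interval of length $1$.

In the new coordinates, $\partial_t\chi=\mu^+-\mu^-+X\cdot\nabla\chi$, where $X=O^T(\dot z+\dot Oy)$. The field $X$ is divergence free. Its component $X_d$ is an affine function of $y'$ with coefficients $O(a)$, and $|X'|\le Ca|y_d|$.

**Step 2: Growth bounds.** Fix $L\ge1$. Let $J=[t_*,t^1]$ be the largest such subinterval of $I$ with $\int_Ja\le L$. Then either $\int_Ja=L$ or $J=I$. On $J$ we have $|z(t)-x^1|\le CL$. We claim that

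$$\int_J\!\int_{B_S}|u|\le C_LS^{d+9/8}\quad(1\le S\le100R),\qquad \int_J\mu(B_S)\le C_LS^{d+1}\quad(1\le S\le10R).\tag{3.9}$$

Let $r=2S+C_L$ and $t\in J$, and put $s=t+3r^2$. Suppose that $t-8r^2$ and $s+1$ belong to $I$. Let $x\in\Gamma(t)$ and $\tilde x\in\Gamma(s)$ be nearest to $z(t)$ and $z(s)$. Parts (iii), (ii) and (iv) of Lemma A.2 give

$$\sup_{B_r(x)}|u(t)|\le Cr^{9/8}\int_{B_{1/4}(\tilde x)}|u(s)|\le Cr^{9/8}\int_s^{s+1}\mu(B_{1/2}(\tilde x))\le Cr^{9/8}\int_s^{s+1}a .$$

Integrating in $t$ gives the first bound of (3.9) over these times. The other times have measure at most $Cr^2$. By (H2) they contribute at most $C_L\varepsilon_*S^{d+3}\le C_L$. The second bound follows from (3.3), applied in a fixed ball around $x^1$.

We record two consequences. First, if $J=I$, then (3.9) excludes the second alternative of (H4) far out in the sequence, so the first alternative holds. Second, with $N=2d+7$,

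$$R^{-N}\Big(\int_Ja+\int_J\!\int_{B_{10R}}|u|\Big)=o(b).\tag{3.10}$$

Under the first alternative of (H3), this follows from (3.9). Under the second, it follows from that alternative together with (3.3) and (H2).

**Step 3: The flux is evenly distributed.** Fix $A\ge2$. Let $f(y',t)$ be supported in $|y'|\le2A$. Suppose that $\sup_J\|f\|_{C^k}=O(b)$ and $\int_J\|f_t\|_{C^k}\,dt=O(1)$ for each $k$. We claim that

$$\int_J\Big(\int f\xi\,d\mu_t-a(t)\int f\,dy'\Big)dt=o(b).\tag{3.11}$$

The left side equals $\int_J\int f_0\xi\,d\mu_t\,dt$, where $f_0=f-\vartheta\int f\,dy'$ has mean zero. Fix a large $S$, and use in (3.1) the functions

$$\phi^\pm=\zeta(|y|/S)\,e^{-(bS^2\pm y_d)|D|}f_0 .$$

By (3.7), these are smooth near the support of $u^\pm$. On $\Gamma(t)$ they differ from $f_0\xi$ by at most $C_Sb^2$.

By (H2) and (3.8), the terms at the endpoints of $J$ and the term containing $\phi_t^\pm$ are at most $C_S\varepsilon_*$. Here $\phi_t^\pm$ includes the motion of the frame.

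The Poisson kernel is homogeneous of degree $1-d$, and $f_0$ has mean zero. So the $j$-th derivatives of its harmonic extension are $O(b|y|^{-d-j})$ for large $|y|$. Therefore $|\Delta\phi^\pm|\le CbS^{-d-2}1_{B_{2S}}$, with $C$ independent of $S$. By (3.9), this term contributes at most $CbS^{-7/8}$.

Passing to the limit along the sequence, and then letting $S\to\infty$, proves (3.11).

**Step 4: The linearized equation.** Fix $\eta_1$ with $\hat\eta_1\in C_c^\infty(\mathbb R^{d-1}\setminus\{0\})$, and set

$$\eta(t)=\exp\Big(-|D|\int_t^{t^1}a\Big)\eta_1,\qquad\text{so that}\quad\eta_t=a|D|\eta .$$

For $t\in J$, these functions lie in a compact subset of the Schwartz class, and they annihilate polynomials. Define

$$h(y',t)=\int_{-1}^1(1_{\{y_d>0\}}-\chi)\,dy_d,\qquad H(t)=\int(1_{\{y_d>0\}}-\chi)\,\eta\xi\,dy=\int h\eta\,\xi(y',0)\,dy'.$$

By (3.7), $|h|\le Cb\langle y'\rangle^{3/2}$ for $|y'|\le2R$.

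In $H'$, the motion of the frame contributes

$$\int\chi\,X\cdot\nabla(\eta\xi)\,dy=-\int_{\{y_d=0\}}X_d\,\eta\xi\,dy'-\int(1_{\{y_d>0\}}-\chi)\,X'\cdot\nabla'(\eta\xi)\,dy .$$

The first term is $O(aR^{-N})$, because $X_d$ is affine. The second is $O(ab^2)$, because $|X'|\le Ca|y_d|$. Hence

$$H'=a\int h\,|D|\eta\ \xi(y',0)\,dy'-\int\eta\xi\,d(\mu^+-\mu^-)+O\big(a(b^2+R^{-N})\big).\tag{3.12}$$

Next use $\phi^\pm=\xi\,e^{\mp y_d|D|}\eta$ in (3.1). The second factor is harmonic. It decreases rapidly in $\{\pm y_d\ge-1\}$, which contains the support of $\xi u^\pm$.

By (H2) and (3.8), the endpoint terms and the term containing $\phi_t^\pm$ are $O(\varepsilon_*)$. The term containing $\Delta\phi^\pm=O(R^{-N})1_{B_{3R}}$ is $o(b)$ by (3.10). On $\Gamma(t)$,

$$\phi^\pm=\xi\,(\eta\mp y_d|D|\eta)+O(b^2\langle y\rangle^{-d-2})1_{B_{3R}}.$$

With (3.9), we obtain

$$\int_J\!\int\eta\xi\,d\mu^\pm\,dt=\pm\int_J\!\int y_d\,|D|\eta\ \xi\,d\mu^\pm\,dt+o(b).$$

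When these are inserted in (3.12), the two fluxes add:

$$H(t^1)-H(t_*)=\int_J\Big(a\int h\,|D|\eta\ \xi(y',0)\,dy'-\int y_d\,|D|\eta\ \xi\,d\mu\Big)dt+o(b).\tag{3.13}$$

**Step 5: The right side of (3.13) is $o(b)$.** By (3.7) and (3.9), inserting $\zeta(|y'|/A)$ into both integrals changes them by at most $C_Lb/A$.

Fix $\sigma\in(0,1)$. At points $y\in\Gamma(t)\cap B_{4A}$, Lemma A.1(i) shows that the normal at scale $4\sigma$ is within $C_Ab\log(2/\sigma)$ of $e_d$. Therefore, once $b$ is small,

$$|h(w',t)-y_d|\le C_Ab\,\sigma\log(2/\sigma)\qquad\text{for }|w'-y'|\le\sigma.\tag{3.14}$$

Let $h^\sigma$ be a mollification of $h$ in $y'$ at scale $\sigma$. By (3.14) and (3.9), we may replace both $h$ and $y_d$ by $h^\sigma$, at a cost of $C_{L,A}\,b\,\sigma\log(2/\sigma)$.

The function $f=\zeta(|y'|/A)\,h^\sigma|D|\eta$ satisfies the assumptions of Step 3. Indeed, the equation for $\chi$ in Step 1 bounds every $y'$-derivative of $f_t$ by $C_{L,A,\sigma}\,\mu_t(B_{CA})$, and (3.9) applies.

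We now use (3.11), then let $\sigma\to0$, and finally let $A\to\infty$. This gives $H(t^1)-H(t_*)=o(b)$.

**Step 6: Conclusion.** If $J=I$, the first alternative of (H4) holds. Then $h(\cdot,t_*)/b$ is locally within $o(1)$ of an affine function, and so $H(t_*)=o(b)$. Otherwise $\eta(t_*)=e^{-L|D|}\eta_1$. In either case,

$$\limsup\frac{|H(t^1)|}b\le C\int\langle y'\rangle^{3/2}\,\big|e^{-L|D|}\eta_1\big|\,dy'.$$

The left side does not depend on $L$, and the right side tends to $0$ as $L\to\infty$. Hence $H(t^1)=o(b)$.

By (3.14), a subsequence of $h(\cdot,t^1)/b$ converges locally uniformly to a continuous function $g$ with $|g|\le C\langle y'\rangle^{3/2}$. Locally, $\Gamma(t^1)$ is within $o(b)$ of the graph of $bg$.

We have shown that $\int g\eta_1\,dy'=0$ for every admissible $\eta_1$. So $\hat g$ is supported at the origin, and $g$ is a polynomial. By its growth, $g$ is affine. Thus $\beta(x^1,1,t^1)=o(b)$, which is a contradiction. ∎

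### 3.4. Propagation of flatness

**Proposition 3.5.** *There is $K=K(d)$ such that, if $\omega_0$ is small, $\Gamma(t)$ is $(K\omega,r_1)$-flat for all $t\in[0,T')$.*

*Proof.* Put $b=K\omega$. We first choose $K$ large, and then $\omega_0$ so small that $4b\le b_*^{d+4}$ and Lemma 3.3 applies. Suppose that $\Gamma(t)$ is $(b,r_1)$-flat on $[0,T'']$. We claim that

$$\beta(x,r,t)\le b/8\qquad\text{for }t\le T'',\ x\in\Gamma(t),\ r\le2r_1 .$$

Let $r_*=b_*^2r_2/4$. For $r\le r_*$, rescale by $r$ and apply Proposition 3.4 on the rescaled interval $[0,t]$, with

$$R=\min\{b^{-1/(d+4)},\ (r_2/4r)^{1/2}\}.$$

Parabolic flatness is Lemma 3.3(c), and (H1) is our assumption. If $K\ge C/b_*$, then (H2) and (H3) follow from Lemma 3.3(b) and (d). The first alternative of (H4) holds because $\delta\le b_*b$.

For $r_*\le r\le2r_1$, use the plane of $\Gamma_0$. By Lemma 3.3(a), only points within $CK^{1-1/d}\omega$ of $\Gamma_0$ have changed phase. So

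$$\beta(x,r,t)\le C\delta+CK^{1-1/d}\omega/r_*\le b/8$$

for large $K$. This proves the claim.

For nearby times $s$ and $t$, the phases are related by a diffeomorphism that is $C^1$-close to the identity. Hence

$$\sup_{x,\ r\le r_1}\beta(x,r,s)\le2\sup_{x,\ r\le2r_1}\beta(x,r,t)+o(1)\qquad\text{as }|s-t|\to0,$$

uniformly on compact time intervals. By Lemma 3.3(a), the distance to $\partial\Omega$ stays above $\frac12$. A continuity argument starting from $t=0$ completes the proof. ∎

### 3.5. Lower bounds on the flux

Fix $0<t_0\le1$ with $5t_0<T'$. Put $m_\pm(t)=\|u^\pm(t)\|_{L^1}$ and $m=m_++m_-$. These functions are nonincreasing.

In §§3.5 and 3.6, constants may also depend on $\Omega$, on $t_0$, on an upper bound for $\|u_0\|_{L^1}$, and on a lower bound for $m(t_0)$. They do not depend on $T'$, on the ratio $m_+/m_-$, or on the smoothness of the data.

**Lemma 3.6.** *Let $r_3=\min\{\sqrt{t_0},r_2\}/100$. For $t\ge t_0$ we have $\sup_\Omega u^\pm(t-10r_3^2)\le Cm_\pm(t)$, and*

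$$c\,m_\pm(t)\operatorname{dist}(x,\Gamma(t))^{9/8}\le u^\pm(x,t)\le C\,m_\pm(t)\operatorname{dist}(x,\Gamma(t))^{7/8}\quad\text{in }\Omega^\pm(t).\tag{3.15}$$

*In particular, $m\ge c$ on $[t_0,5t_0]$.*

*Proof.* We treat $u^+$. Let $E(s)$ be the set of points of $\overline{\Omega^+(s)}$ at distance at least $r_3/4$ from $\Gamma(s)$. By Lemma A.2(iii), $\sup u^+(t-10r_3^2)$ is at most $C$ times a value of $u^+(s)$ on $E(s)$, where $s=t-10r_3^2$ or $s=t-7r_3^2$.

By Lemma A.1(iii) and parabolic flatness, the sets $E(s)$, for $t-10r_3^2\le s\le t$, are joined by paths that stay at distance $cr_3$ from the interface throughout this period. Harnack's inequality, which also holds up to the Neumann boundary, gives

$$\sup_\Omega u^+(t-10r_3^2)\le C\inf_{t-r_3^2\le s\le t}\ \inf_{E(s)}u^+(s)\le Cm_+(t).$$

The supremum of $u^+$ is nonincreasing in time, so the left side is at least $cm_+(t)$. Now (3.15) follows from Lemma A.2(i) and (ii). Iterating $m(t-10r_3^2)\le Cm(t)$ gives the last assertion. ∎

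**Lemma 3.7.** *For $t\ge2t_0$ and $r\le r_2$ we have $\beta(x,r,t)\le Cr^{1/2}$. For $t\ge3t_0$,*

$$\|\nabla u^\pm(t)\|_{C^{1/2}(\overline{\Omega^\pm(t)})}\le Cm_\pm,\qquad |\nabla u^\pm|\ge cm_\pm\ \text{ on }\Gamma(t),\qquad cm_\pm\le-m_\pm'\le Cm_\pm.\tag{3.16}$$

*Proof.* Let $T''<T'$ and $\lambda(t)=\min\{t-t_0,t_0\}$. Define

$$\Lambda=\sup\{\lambda(t)\,r^{-1/2}\beta(x,r,t):\ t_0\le t\le T'',\ x\in\Gamma(t),\ r\le r_2\}.$$

This is finite because the solution is regular. Suppose that $\Lambda$ is very large. Pick $(x,r,t)$ attaining at least $\Lambda/2$, and set $\lambda=\lambda(t)$ and $b=2\Lambda r^{1/2}/\lambda$. Then

$$b/4\le\beta(x,r,t)\le K\omega,\qquad r^{1/2}\le b\le b_*^{d+4},\qquad r\le(\lambda/\Lambda)^2 .$$

Rescale by $r$, and apply Proposition 3.4 on the rescaled interval $[t_0+\lambda/2,t]$ with $R=b^{-1/(d+4)}$. We check its hypotheses.

- We have $R^2r\le r^{1-1/(d+4)}\le r_2$. So parabolic flatness holds, and (H1) follows from the definition of $\Lambda$.
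- (H2) follows from the upper bound in (3.15), since $Cr^{7/8}\le b_*b$.
- (H3) holds by the choice of $R$.
- By the lower bound in (3.15) on $[t_0+\lambda/2,t_0+\lambda]$, the integral in (H4) is at least $c\,r^{9/8}\lambda r^{-2}\ge c\Lambda^{7/4}$.

The conclusion $\beta(x,r,t)\le b/8$ is a contradiction. Hence $\Lambda\le C$.

By Lemma A.1(i), the normal of $\Gamma(t)$ is uniformly $C^{1/2}$ for $t\ge2t_0$. Together with parabolic flatness, this shows that in cylinders of a fixed size the interface is a graph $x_d=h(x',t)$, with $h$ bounded in $L^\infty_tC^{3/2}_{x'}$.

Over a time $r^2$, the mean of $h$ on a disc of radius $r$ changes by at most $Cr^{15/8}$, by (3.3), (3.4) and (3.15). This mean is within $Cr^{3/2}$ of the value at the centre. Hence $h$ is bounded in $C^{3/2,3/4}$.

We use the following boundary Schauder estimate [Li, Ch. IV]. If a caloric function vanishes on a $C^{\ell,\ell/2}$ lateral boundary, where $\ell>1$ is not an integer, then its $C^{\ell,\ell/2}$ norm in a smaller cylinder is bounded by a multiple of its supremum. With $\ell=3/2$ and Lemma 3.6, this gives the first bound in (3.16).

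Let $x\in\Gamma(t)$, and let $n$ be the normal there. For small $s$,

$$cm_\pm s^{9/8}\le u^\pm(x\pm sn,t)\le s|\nabla u^\pm(x,t)|+Cm_\pm s^{3/2}.$$

A small fixed $s$ gives the second bound. The third follows from $m_\pm'=-\mu^\pm(\Omega)$, since the area of $\Gamma(t)$ lies between $c$ and $C$. ∎

### 3.6. Higher-order energy estimates

**Lemma 3.8.** *For $t\ge5t_0$, the interface is locally a graph that is bounded in every space-time $C^k$ norm. The space-time derivatives of $u^\pm$ of order at most $k$ are bounded on $\overline{\Omega^\pm(t)}$ by $C_km_\pm(t)$.*

*Proof.* Fix $k\ge2$, a time $t_2\ge4t_0$ and a point of $\Gamma(t_2)$. Take this point as the origin, with normal $e_d$. Let $\varrho>0$ be small, depending on $k$.

For $s\le\varrho$, let $J_s=\{t\le t_2:\int_t^{t_2}m\le s^2\}$. By Lemma 3.6, $J_\varrho\subset[3t_0,t_2]$. Since $|V|\le Cm$, the interface moves by at most $C\varrho^2$ during $J_\varrho$. By Lemma 3.7, its normal near the origin stays close to $e_d$.

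Hence, on $U^\pm_\varrho\times J_\varrho$, where $U_s^\pm=B_s'\times\{0<\pm y_d<s\}$, we can define $\psi$ by

$$u(y',\psi(y,t),t)=m_\pm(t)\,y_d .$$

The function $\psi$ is continuous across $y_d=0$, where it equals the height $h$. By (3.16), $|\nabla\psi|\le C$ and $\psi_d\ge c$. At each time, the oscillation of $\nabla\psi$ on each $U_\varrho^\pm$ is at most $C\varrho^{1/2}$.

Put $\mathcal A(p)=(p',-(1+|p'|^2)/p_d)$. Then

$$D\mathcal A(p)q\cdot q=|q'-p'q_d/p_d|^2+q_d^2/p_d^2,$$

so $\mathcal A$ is uniformly elliptic on the range of $\nabla\psi$. The heat equation and the Stefan condition become

$$\psi_t-\frac{m_\pm'}{m_\pm}\,y_d\psi_d=\operatorname{div}\mathcal A(\nabla\psi),\qquad h_t=m_+\mathcal A_d(\nabla\psi^+)-m_-\mathcal A_d(\nabla\psi^-),$$

where $\psi^\pm$ denote the restrictions of $\psi$ to the two sides.

Let $v$ be a $y'$-derivative of $\psi$ of order $k$. For test functions $\phi$,

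$$\int_{\{y_d=0\}}v_t\phi+\sum_\pm\int_{U^\pm_\varrho}\Big[(m_\pm v_t-m_\pm'y_dv_d)\phi+m_\pm\big(D\mathcal A(\nabla\psi)\nabla v+F\big)\cdot\nabla\phi\Big]=0.\tag{3.17}$$

Here $F$ is a sum of terms with bounded coefficients. Each is a product of at least two tangential derivatives of $\nabla\psi$, of total order $k$. Define

$$\mathcal E(s)=\sup_{J_s}\int_{B_s'}|\nabla'^kh|^2,\qquad \mathcal D(s)=\sum_\pm\int_{J_s}m_\pm\int_{U_s^\pm}|\nabla\nabla'^k\psi|^2 .$$

Let $\varrho/2\le s<s'\le\varrho$. Choose a cutoff $\theta$ between the corresponding cylinders, with $|\nabla\theta|\le C/(s'-s)$ and $|\theta_t|\le C_\varrho m/(s'-s)$. Take $\phi=\theta^2v$ in (3.17), use $|m'_\pm|\le Cm_\pm$, and sum over $v$. This gives

$$\mathcal E(s)+\mathcal D(s)\le C\sum_{v,\pm}\int_{J_{s'}}m_\pm\Big[\|F\|^2_{L^2(U_{s'}^\pm)}+\frac{C_\varrho}{(s'-s)^2}\Big(\|v\|^2_{L^2(U_{s'}^\pm)}+\|v\|^2_{L^2(B'_{s'})}\Big)\Big]dt .$$

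Apply the Gagliardo–Nirenberg inequality to $\nabla\psi$, minus a constant, on each slice $\{y_d=\text{const}\}$. We get

$$\|F\|_{L^2}\le C_k\varrho^{1/2}\|\nabla\nabla'^k\psi\|_{L^2}+C_{k,\varrho}.$$

By the trace inequality and interpolation with $|\nabla\psi|\le C$, the two squared norms of $v$ are at most $\sigma\|\nabla\nabla'^k\psi\|_{L^2}^2+C_{k,\varrho}\sigma^{-N_k}$ for every $\sigma\in(0,1)$.

Choose $\varrho$ small, and then $\sigma=c_{k,\varrho}(s'-s)^2$. Since $\int_{J_\varrho}m=\varrho^2$, we obtain

$$\mathcal E(s)+\mathcal D(s)\le\tfrac12\mathcal D(s')+C_k(s'-s)^{-N_k'}.$$

As $\mathcal D(\varrho)<\infty$, iteration along radii increasing geometrically to $\varrho$ gives $\mathcal E(\varrho/2)\le C_k$. Thus $\Gamma(t)$ is bounded in every spatial $C^k$ norm for $t\ge4t_0$.

Finally, suppose that $h$ is bounded in $C^{\ell,\ell/2}$. The Schauder estimate bounds $u^\pm$ in that space by $Cm_\pm$. The Stefan condition then bounds $h_t$ in $C^{\ell-1,(\ell-1)/2}$. Together with the spatial bounds, this bounds $h$ in $C^{\ell+1,(\ell+1)/2}$. Induction from $\ell=3/2$, and the standard estimates in the interior and at $\partial\Omega$, finish the proof. ∎

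### 3.7. Proof of Theorem 2.1

Take the data of Lemma 3.2. After rescaling and decreasing $\omega_0$, the preceding estimates apply to the solutions $u^\kappa$.

Let $[0,T^*)$ be the maximal interval on which $u^\kappa$ is regular, and suppose that $T^*<T$. Apply Lemmas 3.6–3.8 with $t_0<T^*/5$. They show that $(u^\kappa,\Gamma^\kappa)$ extends smoothly to $T^*$. The interface there is embedded, and the temperature has strict signs and nonzero gradients on both sides. All compatibility conditions hold at $T^*$, by smoothness. Theorem 3.1 continues the solution, which is smooth across $T^*$ by [Ko]. This is a contradiction, so $T^*\ge T$.

By (1.4), $u^\kappa\to u$ and $\chi^\kappa\to\chi$ in $L^1(\Omega)$, uniformly in time. Since $u_0\not\equiv0$, we have $\|u(t_0)\|_{L^1}>0$ for all small $t_0$. For each such $t_0$, the constants in Lemmas 3.6–3.8 are therefore independent of $\kappa$. By the Arzelà–Ascoli theorem, the convergence is smooth on compact subintervals of $(5t_0,T)$. As $t_0$ is arbitrarily small, the solution is smooth on $(0,T)$.

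Proposition 3.5, Lemma 3.3(a), (3.15), (3.16) and Lemma 3.8 all pass to the limit. This gives the flatness and (2.1).

If $u_0^\pm\not\equiv0$, then $m_\pm>0$ for small times. By (3.16), $m_\pm$ stays positive and $|\nabla u^\pm|>0$ on $\Gamma(t)$. If $u_0^\pm\equiv0$, then $m_\pm\equiv0$ by monotonicity. ∎

## 4. Global well-posedness

### 4.1. Proof of Theorem 2.2

The estimates above now hold on $[5t_0,\infty)$. By (3.16), $m(t)\le Ce^{-ct}$. By Lemma 3.8, the interfaces are uniformly smooth and $\|V\|_{C^k}\le C_ke^{-ct}$. So they converge in every $C^k$ to a smooth interface $\Gamma_\infty$, and

$$\|h\|_{C^k}+\|h_t\|_{C^k}\le C_ke^{-ct}.$$

Let $n$ be the normal of $\Gamma_\infty$. Define $\Psi_t$ by extending $x\mapsto x+h(x,t)n(x)$ with a fixed cutoff, so that $\Psi_t$ is the identity near $\partial\Omega$.

Fix a sign with $u_0^\pm\not\equiv0$, and set $q=u^\pm\circ\Psi_t$. Then $q$ satisfies the boundary conditions of $\varphi_\pm$, and

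$$q_t-\Delta q=F\quad\text{in }\Omega^\pm_\infty,\qquad \|F\|_{C^k}\le C_ke^{-ct}m_\pm(t).$$

Normalize $\varphi_\pm$ in $L^2$, and put $Y=\int q\varphi_\pm$. By (3.15), $Y$ is comparable to $m_\pm$. Therefore

$$Y'/Y=-\lambda_\pm+O(e^{-ct}),$$

and so $Y=c_\pm e^{-\lambda_\pm t}(1+O(e^{-ct}))$ with $c_\pm>0$.

In particular, $F=O(e^{-(\lambda_\pm+c)t})$. Let $\gamma>0$ be smaller than $c$ and than the spectral gaps of both domains. Duhamel's formula gives $\|q-Y\varphi_\pm\|_{L^2}=O(e^{-(\lambda_\pm+\gamma)t})$. Parabolic regularity upgrades this to every $C^k$, which proves (2.2).

Finally,

$$h_t=(|\nabla u^-|-|\nabla u^+|)\circ\Psi_t\cdot\big(1+O(e^{-ct})\big).$$

Integrating from $t$ to $\infty$ gives (2.3). ∎

### 4.2. Proof of Proposition 2.3

We may assume that $\delta\le\omega_0/2$. Let $\Omega_0^-$ coincide near $0$ with the cone $\mathcal C=\{x_d<-\delta|x'|\}$, and let $\Gamma_0$ be smooth away from $0$.

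Choose points $P_1,\dots,P_n\notin\overline{\mathcal C}$ whose convex hull contains $-e_d$ in its interior. Take $\Lambda>1+\max|P_i|$, and consider

$$W(x)=\sum_ie^{x\cdot P_i}-2ne^{-x_d}-\sigma e^{-\Lambda x_d}.$$

We have $W(0)<0$. Choose a large sphere $\Sigma$ about $0$, and then a small $\sigma>0$, so that $W>0$ on $\Sigma$. Also $W(-se_d)<0$ for large $s$.

Up to a positive factor, $W$ is the heat flow at time $\frac12$ of positive masses at the $P_i$ and negative masses at $-e_d$ and $-\Lambda e_d$. Mollifying these masses, we obtain $f\in C_c^\infty(\mathbb R^d\setminus\partial\mathcal C)$ with $f\le0$ in $\mathcal C$ and $f\ge0$ outside. The function $e^{\Delta/2}f$ is positive on $\Sigma$, and negative at one point on each side of $\Sigma$.

Let $u_0=Mf(\cdot/\rho)$ and $w(x,t)=u(\rho x,\rho^2t)/M$. Then $|w|\le\|f\|_{L^\infty}$ and $\partial_t(w+\chi/M)=\Delta w$. The local energy estimate bounds $\nabla w$ in $L^2_{\rm loc}$, and $\chi/M\to0$ uniformly as $M\to\infty$. By compactness, and by uniqueness of bounded solutions of the heat equation, $w\to e^{t\Delta}f$ in $L^2_{\rm loc}$ as $(M,\rho)\to(\infty,0)$.

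Suppose that the solution is smooth on $(0,\infty)$. For $k\ge1/M$, the function $v=(k-w)_+$ satisfies, for every cutoff $\theta$,

$$\frac d{dt}\int\theta^2\Big(\frac{v^2}2+\frac kM(1-\chi)\Big)+\int\nabla v\cdot\nabla(\theta^2v)=\int2\theta\theta_t\Big(\frac{v^2}2+\frac kM(1-\chi)\Big).$$

Since $0\le\frac kM(1-\chi)\le v^2$, this is the usual Caccioppoli inequality, uniformly in $M$.

Consider a cylinder on which $e^{t\Delta}f\ge2k_0>0$. There $\|(k_0-w)_+\|_{L^2}\to0$. De Giorgi's iteration over the levels $k\in[k_0/2,k_0]$ gives $w\ge k_0/2$ on the half cylinder. The same argument applies to $-w$.

Hence, for one large $M$ and all small $\rho$, the function $w(\cdot,\frac12)$ is positive on $\Sigma$ and negative at a point on each side of $\Sigma$. So the solid is disconnected at time $\rho^2/2$.

On the other hand, $u_0$ vanishes near $\Gamma_0$, so Theorem 2.1 shows that the solid is connected for small times. A smooth evolution preserves this, and we have a contradiction. ∎

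## Appendix A. Basic inequalities

**Lemma A.1.** *Let $b\le c$, and let $\Gamma$ be $(b,r)$-flat.*

*(i) If $x,x'\in\Gamma$, $B_{\rho'}(x')\subset B_\rho(x)$ and $\rho\le10\rho'$, then*
$$|\nu(x,\rho)-\nu(x',\rho')|\le C\big(\beta(x,\rho)+\beta(x',\rho')\big).$$

*(ii) Let $\tilde\Gamma$ also be $(b,r)$-flat, and let $x\in\Gamma$ and $0<\sigma\le1$. If $|(\Omega^+\triangle\tilde\Omega^+)\cap B_r(x)|\le\sigma^dbr^d$, then $\operatorname{dist}(x,\tilde\Gamma)\le C\sigma br$.*

*(iii) Let $\rho\le r/20$. Each point of a phase is joined within it to a point at distance at least $\rho$ from $\Gamma$. If two such points are joined within a phase, they are joined by a path at distance at least $\rho/4$ from $\Gamma$. These statements do not use the connectedness of the phases.*

*(iv) Let $4\kappa\le r$ and $G=\Theta_\kappa*\chi-\frac12$, with $\chi=1$ outside $\Omega$. Then $d_H(\{G=0\},\Gamma)\le Cb\kappa$, and $\pm G>0$ at points of $\Omega^\pm$ farther than $Cb\kappa$ from $\Gamma$. For $x\in\Gamma$, on $\{G=0\}\cap B_{2\kappa}(x)$ we have $|\nabla G|\ge c/\kappa$, and $\nabla G/|\nabla G|$ is within $Cb$ of $\nu(x,4\kappa)$.*

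*Proof.* (i) By (1.5), the two half-spaces agree in $B_{\rho'}(x')$ outside the two slabs.

(ii) Let $s=\sigma r/2$. We have $|\Omega^+\cap B_s(x)|=\frac12|B_s|+O(bs^d)$, and by hypothesis the same holds for $\tilde\Omega^+$. So $\tilde\Gamma$ meets $B_s(x)$ at some point $\tilde x$. Its plane in $B_{2s}(\tilde x)$ bisects $B_s(x)$ up to $O(bs^d)$. This plane therefore passes within $Cbs$ of $x$, and by (1.5) so does $\tilde\Gamma$.

(iii) Let $y\in\Omega^+$ have nearest point $x\in\Gamma$, at distance $s$. Join $y$ successively to the points $y_j=x+2^js\,\nu(x,2^{j+2}s)$, $j\ge0$. By (1.5) and (i), the $j$-th segment stays at distance comparable to $2^js$ from $\Gamma$. This proves the first claim.

For the second, choose points along the given path with spacing at most $\rho/100$. Replace each point that is within $\rho$ of $\Gamma$ by $x+\rho\nu(x,4\rho)$, where $x$ is its nearest point on $\Gamma$. By (1.5) at scale $10\rho$, consecutive points are joined by segments at distance at least $\rho/4$ from $\Gamma$. The solid is treated in the same way.

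(iv) Rescale so that $\kappa=1$. In $B_3(x)$, the function $G$ is within $Cb$ in $C^1$ of $G_0((y-x)\cdot\nu(x,4))$. Here $G_0$ is odd and nondecreasing, and $G_0'(0)>0$. At distance at least $1$ from $\Gamma$, we have $G=\pm\frac12$. All the claims follow. ∎

The following estimates are standard; compare [Sa, HLN]. We state them for $v=u^+$, and they hold equally for $u^-$. Put

$$K_r(x,t)=\{(y,s)\in Q_r(x,t):\ y\in\Omega^+(s),\ \operatorname{dist}(y,\Gamma(s))\ge r/4\}.$$

**Lemma A.2.** *Let $b_1$ be small, and let a regular solution be parabolically flat up to scale $\bar r$ on $I$. Let $t\in I$, $x\in\Gamma(t)$, $r\le\bar r$ and $0<\rho\le\frac12$.*

*(i) If $t-r^2\in I$, then $\sup_{Q_{\rho r}(x,t)}v\le C\rho^{7/8}\sup_{Q_r(x,t)}v$.*

*(ii) If $t-r^2\in I$, then $\inf_{K_{\rho r}(x,t)}v\ge c\rho^{9/8}\inf_{K_r(x,t)}v$.*

*(iii) Suppose that $r\le\bar r/100$, that $t-8r^2$ and $s=t+3r^2$ lie in $I$, and that $z\in\Gamma(s)$ satisfies $|z-x|\le r$. Then $\sup_{Q_r(x,t)}v\le C\inf_{K_r(z,s)}v$.*

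*(iv) If $t+r^2\in I$, then $\int_{B_{r/2}(x)}v(t)\le C\int_t^{t+r^2}\mu^+(B_r(x))$.*

*Proof.* Write $y_\nu=(y-x)\cdot\nu/r$, with $\nu$ given by parabolic flatness.

(i) The function $v$ is subcaloric and vanishes where $y_\nu<-b_1$. Comparison in a half cylinder gives $\sup_{Q_{\rho r}}v\le C(\rho+b_1)\sup_{Q_r}v$. Fix $\rho$ so small that $2C\rho\le\rho^{7/8}$, take $b_1\le\rho$, and iterate.

(ii) The function $v$ is nonnegative and caloric where $y_\nu>b_1$. It is at least $\inf_{K_r}v$ on $B_{r/8}(x+r\nu/2)\times(t-r^2,t]$. Hopf's barrier gives $v\ge c(y_\nu-b_1)\inf_{K_r}v$ in $Q_{r/2}$.

On $K_{\rho r}$ we have $y_\nu\ge\rho/4-b_1$. Hence $\inf_{K_{\rho r}}v\ge c\rho\inf_{K_r}v$ whenever $\rho\ge16b_1$. Iterate with a small fixed $\rho$.

(iii) Apply Harnack's inequality along the chain $y_j$ from the proof of Lemma A.1(iii), using time steps proportional to $\operatorname{dist}(y_j,\Gamma)^2$. For some $N=N(d)$, this gives

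$$v(y,s')\le C\Big(\frac r{\operatorname{dist}(y,\Gamma(s'))}\Big)^N\inf_{K_r(z,s)}v\qquad\text{on }Q_{2r}(x,t).$$

Let $\ell=2r-\max\{|y-x|,\sqrt{t-s'}\}$. Suppose that $\ell^Nv$ attains a positive maximum over $\overline{Q_{2r}(x,t)}$ at $(y,s')$.

If $\operatorname{dist}(y,\Gamma(s'))<\theta\ell$, apply (i) in a cylinder of radius $\ell/4$ around the nearest point of the interface. This gives $v(y,s')\le C\theta^{7/8}2^Nv(y,s')$, which is impossible for a small fixed $\theta$. Therefore $\ell^Nv\le Cr^N\inf_{K_r(z,s)}v$. Since $\ell\ge r$ on $Q_r(x,t)$, (iii) follows.

(iv) Let $\phi$ solve the backward heat equation in $B_r(x)\times(t,t+r^2)$ with zero lateral data. As terminal datum take a fixed bump function of height $1$ in $B_{r/4}(x-r\nu/2)$, where $v$ vanishes. Then $0\le\phi\le1$, and $\phi(t)\ge c$ on $B_{r/2}(x)$. Extended by zero, $\phi$ satisfies $\phi_t+\Delta\phi\ge0$. So (3.1) gives $\int v(t)\phi(t)\le\int_t^{t+r^2}\!\int\phi\,d\mu^+$. ∎
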